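\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\SM}{\mathrm{SM}}

\title{A power saving for the Sum-Index problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Sum-Index problem two players share a table $f\colon\Z_N\to\{0,1\}$.
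One of them knows $x$, the other knows $y$, and each sends a single message to
a referee, who has to find $f(x+y)$. The best upper bound on the length of the
messages, $N2^{-\Theta(\sqrt{\log N})}$, dates from 1996, and it has been open
whether a power of $N$ can be saved. We show that $N^{\kappa+o(1)}$ bits
suffice, where $\kappa=2-\log_2(1+\sqrt2)=0.728\ldots$ is the best exponent
known for the group $\Z_2^n$. For an arbitrary abelian group of order $N$ we
obtain $O(N^{0.794})$.

We also treat the version with $k$ players, known as the generalized
addressing function. For every abelian group and every fixed $k$ we give a
protocol with messages of length $N^{\eps_k+o(1)}$, where
$\eps_k=O((\log k/k)^{2/3})$. Consequences include small induced-universal
graphs for circulant graphs and a power saving for non-abelian groups that
have a large abelian subgroup.
\end{abstract}

\section{Introduction and main results}

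Let $G$ be an abelian group of order $N\ge2$. Consider the following game for
$k\ge2$ players and a referee. The input consists of a function
$f\colon G\to\{0,1\}$ and elements $x_1,\ldots,x_k\in G$. The $j$th player
sees $f$ and all the elements except $x_j$. The referee sees all the elements,
but not $f$. Each player sends a string of $c$ bits to the referee, without
seeing the other messages, and the referee must output
\begin{equation}\label{eq:problem}
 f(x_1+\ldots+x_k).
\end{equation}
We call $c$ the \emph{cost} and denote by $\SM_k(G)$ the least cost of a
deterministic protocol that is correct on all inputs. Trivially,
$\SM_k(G)\le N$.

This is the simultaneous messages complexity of the \emph{generalized
addressing function} of Babai, Kimmel and Lokam~\cite{BKL,BGKL}, who count the
referee as one more player. The case $k=2$, $G=\Z_N$ is the \emph{Sum-Index}
problem; it describes one output bit of the cyclic shift and arose in attempts
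to prove superlinear lower bounds for circuits~\cite{NW,Pudlak,PRS}. Sometimes
the two elements are not given to the referee, which changes the cost by at
most $\lceil\log N\rceil$. Throughout, $\log$ is the binary logarithm, and $C$
and the constants in $\lesssim$ are absolute.

The known lower bound is
\begin{equation}\label{eq:lower}
 \SM_k(G)\gtrsim N^{1/k}/k,
\end{equation}
see~\cite{BGKL,PRS}. The known upper bounds depend strongly on the group. For
$G=\Z_2^n$ one has $\SM_2(G)\lesssim N^{0.92}$ and
$\SM_k(G)\le N^{O(\log k/k)}$ for fixed $k$~\cite{BGKL}. Ambainis and
Lokam~\cite{AL} lowered the first exponent to
\[
 \kappa:=2-\log(1+\sqrt2)=0.7284\ldots.
\]
These protocols write $f$ as a polynomial of degree at most $\log N$ in
coordinates that are added without carries. A cyclic group has no such
coordinates, and the bounds for it have been much weaker. Pudl\'ak, R\"odl and
Sgall~\cite{PRS} proved that $\SM_2(\Z_N)\lesssim N\log\log N/\log N$, and
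Ambainis~\cite{Ambainis} improved this to
\begin{equation}\label{eq:ambainis}
 \SM_2(\Z_N)\lesssim N(\log N)^{1/4}\,2^{-\sqrt{\log N}}.
\end{equation}
Both papers save a power of $N$ only when the number of players grows with
$N$. We know of no earlier bound $\SM_k(\Z_N)\lesssim N^{1-\eps}$ for any fixed
$k$.

Kosowski, Uzna\'nski and Viennot~\cite{KUV} call the complexity of Sum-Index a
major open problem. They show that distance labels in graphs with $N$ vertices
and maximum degree three need $2^{-O(\sqrt{\log N})}\,\SM_2(\Z_N)$ bits. This
would be an almost linear lower bound if~\eqref{eq:ambainis} were close to the
truth. Sum-Index is also used in the recent work of Kopelowitz, Korin and
Roditty~\cite{KKR} on approximate distance labels.

Our main result shows that~\eqref{eq:ambainis} is far from the truth: cyclic
groups admit the same exponent as $\Z_2^n$.

\begin{theorem}[Sum-Index]\label{thm:cyclic}
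For every $N\ge2$,
\[
 \SM_2(\Z_N)\le N^{\kappa}\,2^{C\sqrt{\log N}}.
\]
More generally, if an abelian group $G$ of order $N$ is generated by $s$
elements, then $\SM_2(G)\le N^{\kappa}2^{C\sqrt{s\log N}}$.
\end{theorem}

In particular, the lower bound of~\cite{KUV} for distance labels cannot exceed
$N^{0.73}$ for large $N$. We do not determine the exact exponent of Sum-Index,
which lies between $1/2$ and $\kappa$.

With a somewhat larger exponent, the dependence on the number of generators
can be removed.

\begin{theorem}[All abelian groups]\label{thm:abelian}
For every abelian group $G$ of order $N$,
\[
 \SM_2(G)\lesssim N^{0.794}.
\]
\end{theorem}

\paragraph{Many players.}
As the number of players grows, the exponent tends to zero, uniformly over all
abelian groups.

\begin{theorem}[Generalized addressing]\label{thm:many}
For every abelian group $G$ of order $N\ge2$ and every $k\ge2$,
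\[
 \SM_k(G)\le(k\log N)^C\,N^{C(\log k/k)^{2/3}}.
\]
\end{theorem}

Thus a number of players depending only on $\eps$ achieves the cost
$O_\eps(N^\eps)$. For cyclic groups this cost was obtained in~\cite{Ambainis}
with $(\log N)^{c(\eps)}$ players. With $\lceil(\log N)^{3/2}\rceil$ players
our cost is polylogarithmic. By~\eqref{eq:lower} the power $2/3$ cannot be
replaced by a number greater than $1$; whether it can be replaced by $1$ we do
not know.

\paragraph{The method.}
Our approach comes from Malykhin's work~\cite{Malykhin} on low-rank
approximation of Fourier matrices. The situation there was similar. A power
saving was known for $\Z_2^n$, whereas for cyclic groups Sinai~\cite{Sinai}
saved a factor $\exp(c\sqrt{\log N})$; the saving of Dvir and
Liu~\cite{DvirLiu} in the Hamming metric is subpolynomial as well. We borrow
two ideas by which Malykhin obtains a power.

The first is to expand a long product, to collect its terms by order, and to
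use interpolation in one variable so that only the terms of low order are
needed. In~\cite[Lemma~3.4]{Malykhin} the interpolation takes place on a short
window that contains a sum of independent variables with high probability. The
second idea is to work in $\Z_D^m$, where the block $\Z_D$ is large and splits
into many small factors. The gain per block then outweighs the price of
passing to a cyclic group~\cite[Sections~3.4--3.7]{Malykhin}.

The estimates of~\cite{Malykhin} concern approximation over $\mathbb C$, while
we use exact identities over $\F_2$. So we apply none of its theorems and give
all proofs in full. Other borrowed devices are credited where they appear.

\paragraph{Consequences.}
A graph that contains all graphs on $N$ vertices as induced subgraphs has
$2^{\Omega(N)}$ vertices, by counting. Circulant graphs, that is, Cayley graphs
of $\Z_N$, need far fewer.

\begin{corollary}[Universal graphs]\label{cor:universal}
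For all sufficiently large $N$ there is a graph with at most $2^{N^{0.73}}$
vertices that contains every circulant graph on $N$ vertices as an induced
subgraph.
\end{corollary}

The quantity $\SM_2(G)$ makes sense for any finite group, with $f(x_1x_2)$ in
place of~\eqref{eq:problem}.

\begin{corollary}[Non-abelian groups]\label{cor:nonabelian}
If a finite group $G$ has an abelian subgroup $H$, then
$\SM_2(G)\lesssim|G|\,|H|^{-1/5}$. For $G=\mathrm{SL}_2(\F_p)$, $p$ prime, one
has $\SM_2(G)\lesssim|G|^{0.91}$.
\end{corollary}

Theorems~\ref{thm:cyclic} and~\ref{thm:abelian} are proved in Section~2,
Theorem~\ref{thm:many} in Section~3, and the two corollaries in Section~4.

\section{Protocols for two players}

In this section the two elements are called $x$ and $y$. Alice knows $f$ and
$x$, and Bob knows $f$ and $y$. We identify $\{0,1\}$ with $\F_2$.

Here is the plan. If $D$ is a power of two, the group algebra of $\Z_D$ over
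$\F_2$ is $\F_2[T]/(T^D)$, and the group element $z$ corresponds to
\[
 (1+T)^z=\prod_j(1+T^{2^j}),
\]
where $j$ runs over the positions of the binary ones of $z$. This splitting
plays the role of the splitting of a primorial block in~\cite{Malykhin}. The
polynomial $(1+T)^{-y}\prod_j(1+tT^{2^j})$, with $z=x+y$, takes a value known
to Bob at $t=0$ and a value known to Alice at $t=1$, whatever carries occur in
the addition. Its leading coefficient is $T^z$ plus higher powers of $T$.
Removing the higher powers costs a factor $D$, which destroys the gain for a
single block. For $m$ blocks, however, it costs only $mD$, while the gain is a
power of $D^m$.

We write $[M]:=\{1,\ldots,M\}$, $\binom{M}{\le d}:=\sum_{i\le d}\binom Mi$, and
$h(\delta):=-\delta\log\delta-(1-\delta)\log(1-\delta)$. For integers
$0\le d\le M/2$ we have the standard estimates
\begin{equation}\label{eq:entropy}
 \frac{2^{Mh(d/M)}}{M+1}\le\binom Md\le\binom{M}{\le d}\le2^{Mh(d/M)}.
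\end{equation}

\subsection{Partial protocols}

A \emph{partial protocol with domain} $\Omega\subset G^k$ is a protocol that is
correct for all $f$ and all $(x_1,\ldots,x_k)\in\Omega$. The domain does not
depend on $f$, so the referee knows whether the input belongs to it. The
following covering argument is standard; compare~\cite{Ambainis,AL}.

\begin{lemma}[Covering]\label{lem:covering}
Suppose that there is a random partial protocol of cost at most $c$ whose
domain contains each point of $G^k$ with probability at least $p>0$. Then
\[
 \SM_k(G)\le c\left(1+\frac{k\ln|G|}{p}\right).
\]
\end{lemma}

\begin{proof}
Take $n:=\lfloor k\ln|G|/p\rfloor+1$ independent samples. The probability that
their domains fail to cover $G^k$ is at most $|G|^ke^{-pn}<1$. Fix samples that
cover $G^k$. The players send their messages for all of them, and the referee
uses one whose domain contains the input.
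\end{proof}

\subsection{Interpolation at two points}

Let $\cR$ be a commutative $\F_2$-algebra with identity, and let
$u_1,\ldots,u_M\in\cR$ be invertible. For $l\in[M]$ and $S\subset[M]$ put
\[
 \tau_l:=u_l-1,\qquad u_S:=\prod_{l\in S}u_l,\qquad
 \tau_S:=\prod_{l\in S}\tau_l.
\]
The next lemma expresses a product of order $2d$ through products of order at
most $d$. Hermite interpolation is used in a similar way in the private
information retrieval scheme of Woodruff and Yekhanin~\cite{WY}.

\begin{lemma}[Halving the order]\label{lem:halving}
For every integer $d\ge0$ there are
$\alpha_0,\ldots,\alpha_d,\beta_0,\ldots,\beta_d\in\F_2$ such that, for every
$Z\subset[M]$ with $|Z|=2d$,
\begin{equation}\label{eq:halving}
 \tau_Z=\sum_{\substack{S\subset Z\\|S|\le d}}
 \bigl(\alpha_{|S|}\,\tau_S+\beta_{|S|}\,u_Zu_S^{-1}\tau_S\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Write a polynomial $P\in\F_2[t]$ of degree at most $2d$ in two ways:
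\[
 P(t)=\sum_ip_it^i=\sum_ip_i'(t-1)^i.
\]
If $p_i=p_i'=0$ for all $i\le d$, then $P$ is divisible by
$t^{d+1}(t-1)^{d+1}$ and hence is zero. So these $2d+2$ linear functionals span
the dual space, and there is an identity
\[
 p_{2d}=\sum_{i=0}^d(\alpha_ip_i+\beta_ip_i').
\]
By linearity it also holds for polynomials with coefficients in $\cR$. Apply it
to $P(t):=\prod_{l\in Z}(1+t\tau_l)$. Since $1+t\tau_l=u_l+(t-1)\tau_l$, we have
\[
 P(t)=\sum_{S\subset Z}t^{|S|}\tau_S
     =\sum_{S\subset Z}(t-1)^{|S|}u_Zu_S^{-1}\tau_S,
\]
and~\eqref{eq:halving} follows.
\end{proof}

\subsection{Powers of a cyclic block}

The filtration of a modular group algebra by degree, which we use next, is
familiar from bounds for progression-free sets~\cite{BCC,Petrov}. Discarding
terms of higher degree at a polynomial price is analogous to the passage from
border rank to rank~\cite{Bini}. The final choice of parameters is that
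of~\cite{AL}.

\begin{proposition}[The groups $\Z_D^m$]\label{prop:block}
Let $r,m\ge1$, $D:=2^r$ and $M:=rm$. Then
\[
 \SM_2(\Z_D^m)\lesssim DM^3\,2^{\kappa M}.
\]
\end{proposition}

\begin{proof}
We identify elements of $\Z_D^m$ with vectors $z\in\{0,\ldots,D-1\}^m$ and
denote by $|z|$ the integer $z_1+\ldots+z_m$; thus $0\le|z|<mD$. The algebra
\[
 \cR:=\F_2[T_1,\ldots,T_m]/(T_1^D,\ldots,T_m^D)
\]
has the basis $T^z:=T_1^{z_1}\cdots T_m^{z_m}$, $z\in\Z_D^m$. Put
\[
 U(z):=\prod_{i=1}^m(1+T_i)^{z_i}.
\]
Since $(1+T_i)^D=1+T_i^D=1$, we have $U(z+z')=U(z)U(z')$ for all
$z,z'\in\Z_D^m$.

Identify $[M]$ with the set of pairs $l=(i,j)$, $1\le i\le m$, $0\le j<r$, and
put
\[
 u_l:=(1+T_i)^{2^j}=1+T_i^{2^j}.
\]
These elements are invertible, and $\tau_l=T_i^{2^j}$. Let $Z(z)$ be the set of
pairs $(i,j)$ such that $2^j$ occurs in the binary expansion of $z_i$. Then
\begin{equation}\label{eq:splitting}
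 u_{Z(z)}=U(z),\qquad\tau_{Z(z)}=T^z.
\end{equation}

Fix $a\in\Z_D^m$ and an integer $0\le d\le M/4$. For $0\le w<mD$ define a linear
functional $\Lambda_w\colon\cR\to\F_2$ by
\[
 \Lambda_w(T^z):=
 \begin{cases}
  f(a+z),&|z|=w,\\
  0,&|z|\ne w.
 \end{cases}
\]
Both players know these functionals. For every $v\in\Z_D^m$ the element $U(v)$
has constant term $1$, so $U(v)T^z-T^z$ is a sum of monomials of degree greater
than $|z|$. Therefore
\begin{equation}\label{eq:leading}
 \Lambda_{|z|}\bigl(U(v)T^z\bigr)=f(a+z)
 \qquad\text{for all }v,z\in\Z_D^m.
\end{equation}

The messages are as follows. For all $0\le w<mD$ and all $S\subset[M]$ with
$|S|\le d$, Alice sends the bit $A_{w,S}$ and Bob sends the bit $B_{w,S}$, where
\[
 A_{w,S}:=\Lambda_w\bigl(U(x)u_S^{-1}\tau_S\bigr),
 \qquad
 B_{w,S}:=\Lambda_w\bigl(U(a-y)\tau_S\bigr).
\]
The referee computes $z:=x+y-a$, $Z:=Z(z)$ and $w:=|z|$. Suppose that $|Z|=2d$.
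Multiply~\eqref{eq:halving} by $U(a-y)$ and apply $\Lambda_w$.
By~\eqref{eq:splitting} we have $U(a-y)u_Z=U(x)$, and
by~\eqref{eq:leading} the left-hand side becomes $f(a+z)$. Hence
\[
 f(x+y)=\sum_{\substack{S\subset Z\\|S|\le d}}
 \bigl(\alpha_{|S|}B_{w,S}+\beta_{|S|}A_{w,S}\bigr),
\]
and the referee can evaluate this sum.

We have obtained a partial protocol of cost $mD\binom{M}{\le d}$. If $a$ is
chosen uniformly at random, then each pair $(x,y)$ lies in its domain with
probability $2^{-M}\binom{M}{2d}$. Take $d:=\lfloor\delta M/2\rfloor$, where
$\delta:=1-1/\sqrt2$. Lemma~\ref{lem:covering} and~\eqref{eq:entropy} give
\[
 \SM_2(\Z_D^m)
 \lesssim mD\binom{M}{\le d}\cdot M2^M\binom{M}{2d}^{-1}
 \lesssim DM^3\,2^{(1-h(\delta)+h(\delta/2))M}.
\]
To evaluate the exponent, put $q:=\sqrt2-1$. Then $\delta=q/(1+q)$ and
$\delta/2=q^2/(1+q^2)$, so
\[
 h(\delta)=\log(1+q)-\delta\log q,\qquad
 h(\delta/2)=\log(1+q^2)-\delta\log q.
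\]
Since $(1+q)/(1+q^2)=(1+\sqrt2)/2$, we get $1-h(\delta)+h(\delta/2)=\kappa$.
\end{proof}

\subsection{Passage from $\Z_D^m$ to cyclic groups}

Carries inside a block have cost us nothing. Carries between blocks are avoided
by leaving one spare bit in each block.

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Put $L:=\log N$. Decreasing $s$ if necessary, we may assume that
$G=\Z_{N_1}\times\cdots\times\Z_{N_s}$ with all $N_i\ge2$; then $s\le L$. Let
\[
 \rho:=\bigl\lceil\sqrt{L/s}\,\bigr\rceil,\qquad r:=\rho+1,\qquad D:=2^r,
 \qquad m:=\sum_{i=1}^s\left\lceil\frac{\log N_i}{\rho}\right\rceil.
\]
For $x\in G$ write the $i$th coordinate, viewed as an integer in $[0,N_i)$, in
base $2^\rho$, using $\lceil(\log N_i)/\rho\rceil$ digits. Together these digits
form a vector $\widetilde x\in\{0,\ldots,D/2-1\}^m$. There is a homomorphism
$\pi\colon\Z^m\to G$ such that $\pi(\widetilde x)=x$ for all $x$.

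Define $\widetilde f\colon\Z_D^m\to\F_2$ by $\widetilde f(z):=f(\pi(z))$ for
$z\in\{0,\ldots,D-1\}^m$. All coordinates of the integer vector
$\widetilde x+\widetilde y$ are less than $D$, so
$\widetilde f(\widetilde x+\widetilde y)=f(x+y)$. The players may therefore run
a protocol for $\Z_D^m$ on the input
$(\widetilde f,\widetilde x,\widetilde y)$, and
$\SM_2(G)\le\SM_2(\Z_D^m)$.

We have $r\le3\sqrt{L/s}$ and $m\le L/\rho+s$. Hence $D\le2^{3\sqrt L}$ and
\[
 M=rm\le L+L/\rho+rs\le L+4\sqrt{sL}.
\]
Proposition~\ref{prop:block} now gives
$\SM_2(G)\le N^\kappa2^{C\sqrt{sL}}$.
\end{proof}

\subsection{Arbitrary abelian groups}

If $G$ has many small cyclic factors, the spare bits are too expensive. Instead
we write $x$ and $y$ as subset sums of random elements, and look for
representations in which the two subsets are disjoint.

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
We may assume that $N$ is large. In this proof $X\approx Y$ means that $X/Y$
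lies between $(\log N)^{-C}$ and $(\log N)^C$. Let $\delta=0.22709\ldots$ be the
root of $h(\delta)=1-\delta$ in $(0,1/2)$, and put
\[
 \theta:=\frac{\delta}{1-\delta}=0.2938\ldots,\qquad
 b:=\left\lfloor\frac{\log N}{2}\right\rfloor,\qquad
 d:=\lfloor\theta b\rfloor,\qquad M:=2b+2d.
\]
Then $2d\le b$, $2d=\delta M+O(1)$ and $(1-\delta)M=\log N+O(1)$.
By~\eqref{eq:entropy},
\begin{equation}\label{eq:sizes}
 \binom{2b}{b}\approx\binom{M}{2d}\approx N,\qquad
 \binom{b+d}{d}\approx N^{1/2},\qquad
 \binom{M}{b+d}\approx N^{1+\theta}.
\end{equation}
Let $\mathcal P$ be the set of ordered partitions $(A,B,Z)$ of $[M]$ with
$|A|=|B|=b$ and $|Z|=2d$. By~\eqref{eq:sizes},
$\mu:=|\mathcal P|/N^2\approx1$.

Choose $a,a',g_1,\ldots,g_M\in G$ independently and uniformly. Write
$g(S):=\sum_{l\in S}g_l$ and consider the lists
\[
 \mathcal A(x):=\{A\colon|A|=b,\ a+g(A)=x\},\qquad
 \mathcal B(y):=\{B\colon|B|=b,\ a'+g(B)=y\}.
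\]
Fix $x,y$, and let $X$ be the number of $(A,B,Z)\in\mathcal P$ with
$A\in\mathcal A(x)$ and $B\in\mathcal B(y)$. Then $\E X=\mu$.

We estimate the second moment. Two partitions $(A,B,Z)$ and $(A',B',Z')$ are
both counted by $X$ with probability
\begin{equation}\label{eq:pair}
 N^{-2}\,\PP\{g(A)-g(A')=0,\ g(B)-g(B')=0\}.
\end{equation}
The coefficients of $g_l$ in these two equations form the vector $\pm(1,0)$,
$\pm(0,1)$ or $\pm(1,-1)$ if, in passing from one partition to the other, $l$
moves between the first and third parts, the second and third parts, or the
first and second parts, respectively. So for distinct partitions the
probability in~\eqref{eq:pair} is at most $1/N$. If $A\ne A'$, $B\ne B'$ and
$Z\ne Z'$, then moves of at least two kinds occur. The corresponding two
vectors have determinant $\pm1$, so the pair of differences is uniform on
$G^2$ and the probability equals $N^{-2}$. The number of partitions that agree
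with a given one in at least one of the three parts is at most
\[
 2\binom{b+2d}{b}+\binom{2b}{b}\le3\cdot4^b\le3N.
\]
Thus $\E X^2\le\mu(1+3+\mu)$. By the Cauchy--Schwarz inequality,
\[
 \PP\{X>0\}\ge\frac{\mu}{4+\mu}=:2p,\qquad p\approx1.
\]

Each of the two lists has expected length $N^{-1}\binom Mb$. By Markov's
inequality, it is longer than $K:=2(pN)^{-1}\binom Mb$ with probability at most
$p/2$. Let $\Omega$ be the set of pairs $(x,y)$ for which $X>0$ and both lists
have length at most $K$. Every pair belongs to $\Omega$ with probability at
least $p$.

We now give a partial protocol with domain $\Omega$. Let
$\cR:=\F_2[T_1,\ldots,T_M]/(T_1^2,\ldots,T_M^2)$ and $u_l:=1+T_l$. The products
$\tau_S$ form a basis of $\cR$. Define a linear functional by
\[
 \Lambda(\tau_S):=
 \begin{cases}
  f\bigl(a+a'+g([M]\setminus S)\bigr),&|S|=2d,\\
  0,&|S|\ne2d.
 \end{cases}
\]
Alice and Bob send, respectively, the bits
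\begin{align*}
 &\Lambda(u_A\tau_S),
   &&A\in\mathcal A(x),\quad S\subset[M]\setminus A,\quad|S|\le d,\\
 &\Lambda\bigl(u_{[M]\setminus B}\,u_S^{-1}\tau_S\bigr),
   &&B\in\mathcal B(y),\quad S\subset[M]\setminus B,\quad|S|\le d,
\end{align*}
in a fixed order and padded with zeros. A player whose list is longer than $K$
sends only zeros. The referee knows both lists, and for $(x,y)\in\Omega$ he
picks a partition $(A,B,Z)$ counted by $X$. As in~\eqref{eq:leading},
\[
 \Lambda(u_A\tau_Z)=\Lambda(\tau_Z)=f\bigl(a+a'+g(A)+g(B)\bigr)=f(x+y).
\]
Multiply~\eqref{eq:halving} by $u_A$ and apply $\Lambda$. Since
$u_Au_Z=u_{[M]\setminus B}$ and $Z$ is disjoint from $A$ and $B$, this
expresses $f(x+y)$ through the received bits.

By~\eqref{eq:sizes} the cost is at most
\[
 K\binom{b+2d}{\le d}\approx\frac1N\binom Mb\binom{b+2d}{d}
 =\frac1N\binom{M}{b+d}\binom{b+d}{d}\approx N^{1/2+\theta}.
\]
Lemma~\ref{lem:covering} gives $\SM_2(G)\le N^{1/2+\theta}(\log N)^C$, and
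$1/2+\theta<0.794$.
\end{proof}

\section{Protocols for many players}

We write each $x_j$ with $m\asymp\log(kN)$ binary digits and add the digit
vectors as integer vectors, without carrying. The value~\eqref{eq:problem} is a
function of the $m$ digit sums. After a random shift of the inputs, a typical
digit sum lies in a window of length $W\asymp\sqrt k$, much shorter than its
range. Following~\cite[Lemma~3.4]{Malykhin}, we interpolate on the window only.
This gives a polynomial of degree $O(Wm)$, and each of its monomials involves
only $O(Wm/k)$ digits of one of the elements $x_j$.

This argument alone gives the exponent $O(k^{-1/2}\log k)$. To do better we
take a narrower window and try many shifts. The window is now hit rarely, but a
player can see from the other $k-1$ summands that most shifts are useless, and
he omits them. This costs about $\exp(Cm/W^2)$, and the best choice is
$W\asymp(k/\log k)^{1/3}$.

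\subsection{Binary digits in an abelian group}

For $g_1,\ldots,g_m\in G$ and $v\in\Z^m$ write $g(v):=\sum_iv_ig_i$. The next
lemma goes back to Erd\H{o}s and R\'enyi~\cite{ER}.

\begin{lemma}[Almost uniform subset sums]\label{lem:digits}
If $2^m>(kN)^2$, then there are $g_1,\ldots,g_m\in G$ such that the numbers
$n(x):=|\{v\in\{0,1\}^m\colon g(v)=x\}|$ satisfy
\[
 \left|n(x)-\frac{2^m}{N}\right|\le\frac1k\cdot\frac{2^m}{N}
 \qquad\text{for all }x\in G.
\]
\end{lemma}

\begin{proof}
Choose $g_0,g_1,\ldots,g_m$ independently and uniformly. The elements
$g_0+g(v)$, $v\in\{0,1\}^m$, are uniform and pairwise independent. The number
of them equal to a given $x$ has mean $2^m/N$ and variance at most $2^m/N$. By
Chebyshev's inequality it deviates from the mean by more than $2^m/(kN)$ with
probability at most $k^2N2^{-m}<1/N$. Hence some choice works for all $x$.
Removing $g_0$ only permutes the counts.
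\end{proof}

\subsection{Interpolation on a window}

\begin{lemma}[Integer interpolation]\label{lem:newton}
Let $d\ge0$ be an integer. Every function from
$\{s\in\Z^m\colon\|s\|_1\le d\}$ to $\Z$ is the restriction of a rational
polynomial of total degree at most $2d$ that takes integer values on $\Z^m$.
\end{lemma}

\begin{proof}
Enumerate the integers as $(t_0,t_1,t_2,\ldots)=(0,1,-1,2,-2,\ldots)$, so that
$n\le2|t_n|$. Consider the Newton polynomials
\[
 b_n(t):=\prod_{l<n}\frac{t-t_l}{t_n-t_l}.
\]
The nodes $t_0,\ldots,t_{n-1}$ form an interval of integers, and $t_n$ is
adjacent to it. So the denominator is $\pm n!$, and $b_n$ takes integer values
on $\Z$. Also $b_n(t_n)=1$ and $b_n(t_l)=0$ for $l<n$.

For a multi-index $\nu\in\Z_{\ge0}^m$ put $b_\nu(s):=\prod_ib_{\nu_i}(s_i)$ and
$t_\nu:=(t_{\nu_1},\ldots,t_{\nu_m})$. Then $b_\nu(t_\nu)=1$, and
$b_\nu(t_{\nu'})=0$ unless $\nu'\ge\nu$ in every coordinate. Hence the integer
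matrix $(b_\nu(t_{\nu'}))$, indexed by the multi-indices with sum at most $2d$,
is unitriangular when they are ordered by their sums. Thus any integer values
at these points $t_{\nu'}$ are taken by an integer combination of the $b_\nu$,
$\|\nu\|_1\le2d$. These points include all $s$ with $\|s\|_1\le d$.
\end{proof}

\subsection{Choice of the window}

Let $k$ be even, let $\xi_1,\ldots,\xi_k$ be independent uniform vectors in
$\{-1,1\}^m$, and put
\[
 \zeta:=\xi_1+\ldots+\xi_k,\qquad\Phi(t):=\PP\{\|\zeta\|_2^2\le t\}.
\]
Since $k$ is even, $\Phi(t)>0$ for all $t\ge0$. We need a doubling inequality
of a well-known type; see~\cite{AY}.

\begin{lemma}[Doubling]\label{lem:doubling}
For every $t>0$ we have $\Phi(4t)\le13^m\Phi(t)$.
\end{lemma}

\begin{proof}
The vector $\zeta$ is distributed as $V-V'$, where $V,V'$ are independent
copies of $\xi_1+\ldots+\xi_{k/2}$. Put $\rho:=\sqrt t$ and choose a maximal
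$\rho/2$-separated subset of the range of $V$; call its points centres. Assign
each value of $V$ to a centre within distance $\rho/2$, and let $p_a$ be the
probability that $V$ is assigned to $a$. Then $\Phi(t)\ge\sum_ap_a^2$.

If $\|V-V'\|_2\le2\rho$, the two centres are within distance $3\rho$. By
comparing volumes of balls of radii $\rho/4$ and $13\rho/4$, at most $13^m$
centres lie within distance $3\rho$ of a given one. Therefore
\[
 \Phi(4t)\le\sum_{\|a-a'\|_2\le3\rho}p_ap_{a'}
 \le\sum_{\|a-a'\|_2\le3\rho}\frac{p_a^2+p_{a'}^2}{2}
 \le13^m\sum_ap_a^2.\qedhere
\]
\end{proof}

For $R>0$ define the events
\begin{equation}\label{eq:events}
 E_j:=\{\|\zeta-\xi_j\|_2^2\le R\},\qquad
 E:=\{\|\zeta\|_2^2\le R\}\cap E_1\cap\ldots\cap E_k.
\end{equation}
The event $E_j$ does not depend on $\xi_j$. We choose $R$ so that $E_j$ is not
much more likely than $E$, by the pigeonhole argument that
Bourgain~\cite{Bourgain} used for Bohr sets.

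\begin{lemma}[A stable window]\label{lem:window}
Let $\lambda:=\sqrt{2\ln(2k)}$ and $W\ge2\lambda$. There is $R\le4W^2m$ such
that $\PP(E)>0$ and
\[
 \PP(E_j)\le K\,\PP(E),\quad j=1,\ldots,k,
 \qquad\text{where }K:=4\cdot13^{4m/W^2+2\lambda^2}.
\]
\end{lemma}

\begin{proof}
Put $t_0:=W^2m$ and $\Delta:=2m+4\lambda W\sqrt m$. Since $W\ge2\lambda>2$, we
have $\Delta\le3t_0$. So $J:=\lfloor3t_0/\Delta\rfloor$ is positive and
$J\ge t_0/\Delta$. By Lemma~\ref{lem:doubling},
\[
 \prod_{i=0}^{J-1}\frac{\Phi(t_0+(i+1)\Delta)}{\Phi(t_0+i\Delta)}
 \le\frac{\Phi(4t_0)}{\Phi(t_0)}\le13^m.
\]
Moreover,
\[
 \frac mJ\le\frac{\Delta}{W^2}
 =\frac{2m}{W^2}+\frac{4\lambda\sqrt m}{W}
 \le\frac{4m}{W^2}+2\lambda^2.
\]
Hence there is $t$ with $t_0\le t\le4t_0-\Delta$ and
\begin{equation}\label{eq:regular}
 \Phi(t+\Delta)\le\frac K4\,\Phi(t).\end{equation}
We take $R:=t+\Delta-m$.

First we bound $\PP(E_j)$ from above. Write
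\[
 \|\zeta\|_2^2=\|\zeta-\xi_j\|_2^2+2\langle\zeta-\xi_j,\xi_j\rangle+m.
\]
Given $\zeta-\xi_j$, the inner product is nonpositive with probability at least
$1/2$. Thus
\begin{equation}\label{eq:active}
 \PP(E_j)\le2\Phi(R+m)=2\Phi(t+\Delta).
\end{equation}

Next we bound $\PP(E)$ from below. Condition on a value of $\zeta$ with
$\|\zeta\|_2^2\le t$. The coordinates of $\xi_j$ remain independent, and by
symmetry its conditional mean is $\zeta/k$. So $\langle\zeta,\xi_j\rangle$ has
nonnegative conditional mean, and Hoeffding's inequality gives
\[
 \PP\bigl\{\langle\zeta,\xi_j\rangle<-\lambda\|\zeta\|_2\bigm|\zeta\bigr\}
 \le e^{-\lambda^2/2}=\frac1{2k}.
\]
With conditional probability at least $1/2$ we therefore have, for all $j$,
\[
 \|\zeta-\xi_j\|_2^2=\|\zeta\|_2^2-2\langle\zeta,\xi_j\rangle+m
 \le t+2\lambda\sqrt{4t_0}+m=R.
\]
Since also $t\le R$, it follows that $\PP(E)\ge\Phi(t)/2>0$. Together
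with~\eqref{eq:regular} and~\eqref{eq:active} this proves the lemma.
\end{proof}

\subsection{The protocol}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
We have $\SM_{k+1}(G)\le\SM_k(G)$, since the first $k$ players can run a
protocol for the function $f(\,\cdot+x_{k+1})$. For bounded $k$ the theorem
follows from $\SM_k(G)\le N$. So we may assume that $k$ is even and so large
that
\[
 W:=\bigl\lceil(k/\log k)^{1/3}\bigr\rceil
 \quad\text{satisfies}\quad2\lambda\le W\le k/2.
\]
Put $m:=\lfloor2\log(kN)\rfloor+1$. Fix $g_1,\ldots,g_m$ from
Lemma~\ref{lem:digits} and $R,K$ from Lemma~\ref{lem:window}.

A \emph{trial} consists of the following independent random choices: uniform
elements $a_1,\ldots,a_k\in G$ and, for every $j\le k$ and $x\in G$, a uniformly
chosen vector $\sigma_j(x)\in\{0,1\}^m$ with $g(\sigma_j(x))=x$. For an input
$(x_1,\ldots,x_k)$ put
\[
 v_j:=\sigma_j(x_j-a_j),\qquad\xi_j:=2v_j-\1,
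\]
where $\1:=(1,\ldots,1)$. The $j$th player knows all these vectors except the
$j$th ones. Call the trial \emph{good} if $\xi_1,\ldots,\xi_k$ satisfy the
condition $E$ of~\eqref{eq:events}. Call the $j$th player \emph{active} if they
satisfy $E_j$; he can check this himself.

The vectors $v_j$ are independent, and $\PP\{v_j=v\}=1/(Nn(g(v)))$ for any
input. By Lemma~\ref{lem:digits} their joint density with respect to the
uniform distribution lies between $(1+1/k)^{-k}\ge1/4$ and $(1-1/k)^{-k}\le4$.
Let $p>0$ be the probability that a trial is good. By Lemma~\ref{lem:window} a
given player is active with probability at most $16Kp$.

We show how the referee finds the answer from a good trial. Put
\[
 s:=v_1+\ldots+v_k-\frac k2\1=\frac12(\xi_1+\ldots+\xi_k)\in\Z^m.
\]
Then
\[
 f(x_1+\ldots+x_k)=\varphi(s),\qquad
 \varphi(s):=f\Bigl(a_1+\ldots+a_k+g\bigl(s+\tfrac k2\1\bigr)\Bigr),
\]
and all players know the function $\varphi\colon\Z^m\to\{0,1\}$. In a good
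trial $\|s\|_1\le\frac12\sqrt{mR}\le Wm$. By Lemma~\ref{lem:newton}, on this
window $\varphi$ agrees with an integer-valued polynomial of degree at most
$2Wm$. The players choose it by a fixed rule, so it depends only on $f$ and the
random choices.

Substitute the expression for $s$ into this polynomial and make the result
multilinear in the $km$ Boolean variables $v_{j,i}$. The degree does not
increase. The coefficients are alternating sums of values on the Boolean cube,
so they are integers. Reducing modulo $2$, we obtain a multilinear polynomial
$Q(v_1,\ldots,v_k)$ over $\F_2$ of degree at most $2Wm$ that
equals~\eqref{eq:problem} whenever the trial is good.

Now we distribute the monomials among the players as in~\cite{BGKL}. Assign
each monomial of $Q$ to the first $j$ for which its degree in $v_j$ is at most
$2Wm/k$. This gives
\[
 Q=\sum_{j=1}^k\ \sum_{\substack{S\subset[m]\\|S|\le2Wm/k}}
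 Q_{j,S}\prod_{i\in S}v_{j,i},
\]
where the polynomials $Q_{j,S}$ do not involve $v_j$. The \emph{report} of the
$j$th player is the list of the values of the $Q_{j,S}$. The referee knows all
$v_j$, so he can evaluate $Q$ from the $k$ reports. A report has length
\[
 \ell:=\binom{m}{\le2Wm/k}\le\left(\frac{ek}{2W}\right)^{2Wm/k}.
\]

Our random partial protocol consists of $\lceil1/p\rceil$ independent trials. A
player who is active in at most $256kK$ of them sends his reports for those
trials, in order and padded with zeros; otherwise he sends only zeros. The
referee knows who is active in which trial, so he can read the messages. In a
good trial all players are active. Hence the protocol is correct if some trial
is good and no player exceeds the limit, and this condition does not involve
$f$.

For any input, some trial is good with probability at least $1-1/e$. A given
player is active in at most $32K$ trials on average, so he exceeds the limit
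with probability at most $1/(8k)$. The input therefore lies in the domain with
probability at least $1-1/e-1/8>1/2$. By Lemma~\ref{lem:covering},
\[
 \SM_k(G)\le256kK\ell\,(1+2k\ln N)
 \le(k\log N)^C\exp\left(Cm\Bigl(\frac1{W^2}+\frac{W\log k}{k}\Bigr)\right).
\]
Both $1/W^2$ and $W\log k/k$ are $O((\log k/k)^{2/3})$, and
$m\lesssim\log N+\log k$. The term $\log k$ contributes only a factor $k^C$,
which completes the proof.
\end{proof}

\section{Consequences}

\subsection{Universal graphs}

We use the usual construction of a universal graph from adjacency
labels~\cite{KNR}.

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
Fix a protocol for $\Z_N$ of cost $c=\SM_2(\Z_N)$. Let $A(f,x)$ and $B(f,y)$ be
the messages of Alice and Bob, and let $\Gamma(x,y,A,B)$ be the output of the
referee. Consider the graph on $\Z_N\times\{0,1\}^c\times\{0,1\}^c$ in which
$(x,A,B)$ and $(x',A',B')$ are adjacent if $x\ne x'$ and
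\[
 \Gamma(x,-x',A,B')=\Gamma(x',-x,A',B)=1.
\]
A circulant graph is given by an even function $f\colon\Z_N\to\{0,1\}$:
distinct $x,x'$ are adjacent when $f(x-x')=1$. Since the protocol is correct,
the map
\[
 x\longmapsto\bigl(x,\,A(f,x),\,B(f,-x)\bigr)
\]
embeds it as an induced subgraph. The number of vertices is $N4^c$, which is at
most $2^{N^{0.73}}$ for large $N$ by Theorem~\ref{thm:cyclic}.
\end{proof}

\subsection{Non-abelian groups}

A saving passes from a subgroup to the whole group; compare~\cite{BGKL}.

\begin{proof}[Proof of Corollary~\ref{cor:nonabelian}]
Fix representatives of the left cosets and of the right cosets of $H$. Write
$x=ax'$ and $y=y'b$, where $x',y'\in H$ and $a,b$ are representatives. Then
$f(xy)=f_{a,b}(x'y')$, where $f_{a,b}(w):=f(awb)$ for $w\in H$. Alice sends,
for every possible $b$, her message in a protocol for $H$ on the input
$(f_{a,b},x')$. Bob does the same for every possible $a$ and the input
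$(f_{a,b},y')$. The referee knows $a$ and $b$ and selects the two relevant
messages. Hence
\[
 \SM_2(G)\le\frac{|G|}{|H|}\,\SM_2(H),
\]
and the first claim follows from Theorem~\ref{thm:abelian}.

The group $\mathrm{SL}_2(\F_p)$ has order $p^3-p$, and its upper unitriangular
matrices form a cyclic subgroup of order $p$. Theorem~\ref{thm:cyclic} gives
the bound $p^{2+\kappa+o(1)}$, and $(2+\kappa)/3<0.91$.
\end{proof}

\section*{Statement on the use of AI}

This paper, including its proofs, was written by an AI system. It has not been
refereed or formally verified.

\begin{thebibliography}{99}

\bibitem{AY}
N.~Alon, R.~Yuster,
``The 123 theorem and its extensions'',
\emph{J. Combin. Theory Ser. A} \textbf{72} (1995), 322--331.

\bibitem{Ambainis}
A.~Ambainis,
``Upper bounds on multiparty communication complexity of shifts'',
\emph{Proc. STACS 1996}, Lecture Notes in Comput. Sci. 1046, 631--642.

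\bibitem{AL}
A.~Ambainis, S.~V.~Lokam,
``Improved upper bounds on the simultaneous messages complexity of the
generalized addressing function'',
\emph{Proc. LATIN 2000}, Lecture Notes in Comput. Sci. 1776, 207--216.

\bibitem{BGKL}
L.~Babai, A.~G\'al, P.~G.~Kimmel, S.~V.~Lokam,
``Communication complexity of simultaneous messages'',
\emph{SIAM J. Comput.} \textbf{33} (2003), 137--166.

\bibitem{BKL}
L.~Babai, P.~G.~Kimmel, S.~V.~Lokam,
``Simultaneous messages vs.\ communication'',
\emph{Proc. STACS 1995}, Lecture Notes in Comput. Sci. 900, 361--372.

\bibitem{Bini}
D.~Bini,
``Relations between exact and approximate bilinear algorithms. Applications'',
\emph{Calcolo} \textbf{17} (1980), 87--97.

\bibitem{BCC}
J.~Blasiak, T.~Church, H.~Cohn, J.~A.~Grochow, E.~Naslund, W.~F.~Sawin,
C.~Umans,
``On cap sets and the group-theoretic approach to matrix multiplication'',
\emph{Discrete Analysis} (2017), paper no.~3.

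\bibitem{Bourgain}
J.~Bourgain,
``On triples in arithmetic progression'',
\emph{Geom. Funct. Anal.} \textbf{9} (1999), 968--984.

\bibitem{DvirLiu}
Z.~Dvir, A.~Liu,
``Fourier and circulant matrices are not rigid'',
\emph{Theory Comput.} \textbf{16} (2020), 1--48.

\bibitem{ER}
P.~Erd\H{o}s, A.~R\'enyi,
``Probabilistic methods in group theory'',
\emph{J. Analyse Math.} \textbf{14} (1965), 127--138.

\bibitem{KNR}
S.~Kannan, M.~Naor, S.~Rudich,
``Implicit representation of graphs'',
\emph{SIAM J. Discrete Math.} \textbf{5} (1992), 596--603.

\bibitem{KKR}
T.~Kopelowitz, A.~Korin, L.~Roditty,
``Hardness results for approximate distance labeling in sparse graphs'',
arXiv:2611.02821.

\bibitem{KUV}
A.~Kosowski, P.~Uzna\'nski, L.~Viennot,
``Hardness of exact distance queries in sparse graphs through hub labeling'',
\emph{Proc. PODC 2019}; arXiv:1902.07055.

\bibitem{Malykhin}
Y.~Malykhin,
``Low-dimensional approximation of uniformly bounded orthonormal systems'',
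arXiv:2609.37790.

\bibitem{NW}
N.~Nisan, A.~Wigderson,
``Rounds in communication complexity revisited'',
\emph{SIAM J. Comput.} \textbf{22} (1993), 211--219.

\bibitem{Petrov}
F.~Petrov,
``Combinatorial results implied by many zero divisors in a group ring'',
arXiv:1606.03256.

\bibitem{Pudlak}
P.~Pudl\'ak,
``Unexpected upper bounds on the complexity of some communication games'',
\emph{Proc. ICALP 1994}, Lecture Notes in Comput. Sci. 820, 1--10.

\bibitem{PRS}
P.~Pudl\'ak, V.~R\"odl, J.~Sgall,
``Boolean circuits, tensor ranks, and communication complexity'',
\emph{SIAM J. Comput.} \textbf{26} (1997), 605--633.

\bibitem{Sinai}
A.~Sinai,
``Nonrigidity of the trigonometric system in $L_p$ for $1\le p<2$'',
arXiv:2608.12170.

\bibitem{WY}
D.~Woodruff, S.~Yekhanin,
``A geometric approach to information-theoretic private information
retrieval'',
\emph{SIAM J. Comput.} \textbf{37} (2007), 1046--1056.

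\end{thebibliography}
\end{document}
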